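\documentclass[a4paper, 10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsfonts, amssymb, amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ra}{\rightarrow}
\newcommand{\ol}{\overline}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Spd}{Spd}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Tr}{Tr}

\title{On mod $p$ non-abelian Lubin-Tate theory for $\GL_n(F)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be any finite extension of $\mb{Q}_p$ and let $n \geq 2$. We determine the mod $p$ \'etale cohomology of the Lubin-Tate tower for $\GL_n(F)$. It vanishes in every degree $i \geq 2$, so for $n \geq 3$ the middle degree is zero. In degree one it is $U/U^p$, where $U$ is the group of units of the tower. We then show that $U$ represents Scholze's candidate for the mod $p$ Langlands and Jacquet-Langlands correspondences: for every admissible mod $p$ representation $\pi$ of $\GL_n(F)$, the group $\Ext^i(\pi,U)$ is dual to Scholze's functor in degree $2n-2-i$. The main step is a substitute at $l=p$ for Berkovich's theorem on vanishing cycles.
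\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Non-abelian Lubin-Tate theory, conjectured by Carayol in \cite{ca} and proved by Harris and Taylor in \cite{ht}, finds the local Langlands and Jacquet-Langlands correspondences for $G = \GL_n(F)$ in the $l$-adic cohomology of the Lubin-Tate tower, in the middle degree $n-1$. One would like to have such a theory modulo $p$, where the correspondences are poorly understood beyond $\GL_2(\mb{Q}_p)$. The question was taken up by Chojecki in \cite{ch1} (see \cite{ch2} for $p$-adic coefficients). He studied the groups
$$H^i_{LT} = \varinjlim_K H^i(\mc{M}_K, k),$$
where $\mc{M}_K$ is the Lubin-Tate space of level $K$ over $\mb{C}_p$ and $k$ is a field of characteristic $p$, which for us will be finite. For $\GL_2(\mb{Q}_p)$ he proved that $H^1_{LT}$ contains $\pi \otimes \bar{\rho}$, with $\pi$ supersingular and $\bar\rho$ its Galois representation, and that $H^1_{LT}$ is not admissible. He proposed to look for the correspondence for other groups in the same place.

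Later work went around these large groups. Scholze (\cite{sc4}) attached to an admissible representation $\pi$ of $G$ a sheaf $\mc{F}_{\pi}$ on the Gross-Hopkins period space. He proved that
$$\mc{S}^i(\pi) = H^i(\mb{P}^{n-1}_{\mb{C}_p}, \mc{F}_{\pi})$$
is an admissible representation of $D^{\times}$, where $D$ is the division algebra of invariant $1/n$, with a commuting action of the Weil group $W_F$. This functor is the current candidate for the correspondences (see for instance \cite{pa}, \cite{jl}, \cite{hm}, \cite{hw}, \cite{li}). Colmez, Dospinescu and Nizio\l{} (\cite{cdn1}, \cite{cdn2}) treated the Drinfeld tower in dimension one. We know of no earlier description of the groups $H^i_{LT}$ for $n \geq 3$.

In this article we describe them for all $n$, all $F$ and all $p$. Let
$$U = \varinjlim_K \mc{O}(\mc{M}_K)^{\times}$$
be the group of invertible functions on the tower. We prove two main results.

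\medskip
\noindent (1) \emph{The mod $p$ cohomology of the tower is given by Kummer theory} (Theorem \ref{vanishing}):
$$H^1_{LT}(1) \simeq U \otimes_{\mb{Z}} k, \qquad H^i_{LT} = 0 \ \textrm{ for all } i \geq 2.$$
The $p$-adically completed cohomology also vanishes for $i \geq 2$. Hence the direct mod $p$ analogue of Carayol's conjecture is false for every $n \geq 3$.

\medskip
\noindent (2) \emph{The units represent Scholze's functor} (Theorem \ref{main}). For every admissible mod $p$ representation $\pi$ of $G$ and every $i$ there is a $D^{\times} \times W_F$-equivariant isomorphism
$$\Ext^i_{\mb{Z}[G]}(\pi, U) \simeq \mc{S}^{2n-2-i}(\pi)^{\vee}(2-n),$$
where $\Ext$ is taken among smooth $\mb{Z}[G]$-modules.

\medskip
Together they say where the correspondences are: not in $\Hom_G(\pi, H^{n-1}_{LT})$, but in $\Ext^{n-2}_G(\pi, H^1_{LT})$. For $n=2$ these are the same group. More precisely, suppose that $\mc{S}^{n-1}(\pi) \simeq \bar\rho \otimes \sigma$, with $\bar\rho$ absolutely irreducible of dimension at least two. Then (Theorem \ref{mult})
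$$\Hom_{W_F}\big(\bar\rho^{\vee}(1-n), \Ext^{n-2}_G(\pi, H^1_{LT})\big) \simeq \sigma^{\vee}.$$
With Scholze's local-global compatibility, this extends Chojecki's realisation theorem to $\GL_2(F)$ for every $F$ and computes the multiplicity space (Corollary \ref{gltwo}). We do not construct a mod $p$ Langlands correspondence for $\GL_n(F)$. We show that the tower carries the one which Scholze's functor carries, in the cases where the latter is known.

Let us explain the difficulty in (1). For $l \neq p$, a theorem of Berkovich (\cite{ber}) identifies the cohomology of $\mc{M}_K$ with stalks of vanishing cycles. For $l=p$ this fails (Remark 3.8.(iv) of \cite{ber}), which is the obstacle pointed out in \cite{ch1}. On the other hand, the tower becomes perfectoid at infinite level (\cite{we}, \cite{sw}), and affinoid perfectoid spaces have no mod $p$ cohomology above degree one. This only shows that a class of degree at least two dies locally, at a level which may grow as one approaches the boundary. Since $\mc{M}_K$ is not quasi-compact, no continuity theorem gives a single level which works everywhere.

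We get such a level by replacing $\mc{M}_K$ with the adic spectrum $\ol{\mc{M}}_K$ of a Banach algebra of bounded functions, which is quasi-compact. In Section 2 we show that the limit of the spaces $\ol{\mc{M}}_K$ is affinoid perfectoid. In Section 3, which is the heart of the paper, we prove that $\mc{M}_K$ and $\ol{\mc{M}}_K$ have the same mod $p$ cohomology. We use the method of Faltings, that is, toric towers and almost purity, in the form given in \cite{sc2}. The new point is that on a closed polydisc the error made by this method tends to zero as the radius tends to one, so that on the open polydisc it disappears. Related results are the study of the $\mc{O}^+$-cohomology of the open ball up to bounded torsion in \cite{bssw} and, over $\mb{C}$, Benoist's comparison of a Stein space with its algebra of functions (\cite{be}).

We deduce (1) in Section 4. In Section 5 we combine it with the Poincar\'e duality of Mann (\cite{ma}) to get (2). The closest earlier result here is a spectral sequence of \cite{cdn2}, which relates $\mc{S}^i(\pi)$ to continuous maps from $\pi^{\vee}$ into the cohomology of the perfectoid space at infinite level. Section 6 contains the applications to the Langlands correspondence. The proofs of (1) and (2) are purely local.

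\section{Geometry of the Lubin-Tate tower}

Let $F$ be a finite extension of $\mb{Q}_p$ with ring of integers $\mc{O}_F$ and uniformiser $\varpi$. Let $\breve{\mc{O}}$ be the completion of the maximal unramified extension of $\mc{O}_F$, and let $C = \mb{C}_p$. We fix $n \geq 2$ and put $d = n-1$ and $G = \GL_n(F)$. The coefficient field $k$ is a finite extension of $\mb{F}_p$.

\subsection{Drinfeld's rings}

Let $R_m$ be the deformation ring, with Drinfeld level $\varpi^m$ structure, of the formal $\mc{O}_F$-module of dimension one and height $n$ over $\bar{\mb{F}}_p$. We recall the following facts from \S 4 of \cite{dr}. We have $R_0 = \breve{\mc{O}}[[u_1, \dots, u_d]]$. The ring $R_m$ is finite free over $R_0$, and $R_m[1/p]$ is \'etale over $R_0[1/p]$. For $m \geq 1$, the ring $R_m$ is local with residue field $\bar{\mb{F}}_p$, and its maximal ideal is generated by the coordinates of the $n$ points of the universal Drinfeld basis.

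Let $(\mc{M}_K)_K$ be the Lubin-Tate tower over $C$, indexed by the compact open subgroups of $G$. The group $G \times D^{\times} \times W_F$ acts on it. We write $\mc{M}_m$ for the space of principal level $\varpi^m$, and $\mc{M}_m^{(0)}$ for the generic fibre of $\Spf R_m$ over $C$. The action of a uniformiser of $D$ gives identifications, compatible in $m$,
$$\mc{M}_m = \mb{Z} \times \mc{M}_m^{(0)}.$$
By \cite{str}, the group $W_F$ acts on the set of connected components of $\mc{M}_m$ through an abelian quotient.

The next lemma is a finite level form of Weinstein's observation (\cite{we}) that Frobenius is surjective at infinite level. It matters for us that it involves no completion along the maximal ideal.

\begin{lemm}\label{frob}
For $m \geq 1$, the image of $R_m \ra R_{m+1}/\varpi$ consists of $p$-th powers.
\end{lemm}

\begin{proof}
Modulo $\varpi$, the endomorphism $[\varpi]$ of the universal formal module has derivative zero. Hence it is of the form $g(Z^p)$ with $g \in Z \cdot (R_0/\varpi)[[Z]]$. Let $X = (X_1, \dots, X_n)$ and $X'$ be the Drinfeld bases of levels $m$ and $m+1$, so that $X_i = [\varpi](X_i')$. Every element of $R_m/\varpi$ is a power series in $X$ over $\bar{\mb{F}}_p$. Applying this to the coefficients of $g$, we find $\Phi \in Z \cdot \bar{\mb{F}}_p[[Z, \xi_1, \dots, \xi_n]]$ such that
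$$X_i = \Phi(X_i'^{\,p}, X) \quad \textrm{in } R_{m+1}/\varpi.$$
Let $z_1, \dots, z_n$ lie in the maximal ideal $\mf{n}$ of a complete local noetherian $\bar{\mb{F}}_p$-algebra. Since $Z$ divides $\Phi$, the map $\xi \mapsto (\Phi(z_i, \xi))_i$ is a contraction of $\mf{n}^{\oplus n}$, and so it has a unique fixed point. Let $\Psi$ be this fixed point in the universal case $\bar{\mb{F}}_p[[z_1, \dots, z_n]]$. By uniqueness, $X = \Psi(X_1'^{\,p}, \dots, X_n'^{\,p})$. So each element of the image of $R_m$ is a power series in the $X_i'^{\,p}$ over a perfect field, and hence a $p$-th power.
\end{proof}

\subsection{Bounded functions}\label{bounded}

We use the language of diamonds (\cite{sc5}). A complete Tate Huber pair $(S,S^+)$ over $C$ defines a spatial diamond $\Spd(S,S^+)$. Its points with values in an affinoid perfectoid space $\Spa(A,A^+)$ over $C$ are the maps of pairs $(S,S^+) \ra (A,A^+)$ over $C$. A rigid space defines a locally spatial diamond with the same \'etale site (\cite{sc5}, \S 15), and we do not distinguish the two.

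Let $\mb{B}$ be the open unit polydisc over $C$ with coordinates $u_1, \dots, u_d$. We put
$$B = \mb{Z} \times \mb{B} = \mc{M}_0, \qquad \Lambda = \prod_{\mb{Z}} \mc{O}_C[[u_1, \dots, u_d]], \qquad \ol{B} = \Spd(\Lambda[1/p], \Lambda).$$
Thus $\Lambda$ is the ring of functions on $B$ bounded by $1$. We give it the \emph{$p$-adic} topology. There is a natural map $B \ra \ol{B}$.

Let $S$ be a finite \'etale $\Lambda[1/p]$-algebra and let $S^+$ be the integral closure of $\Lambda$ in $S$. We get finite \'etale maps
$$\ol{Y} = \Spd(S,S^+) \ra \ol{B}, \qquad Y = \ol{Y} \times_{\ol{B}} B \ra B.$$
Put $\Lambda_m = \Lambda \otimes_{R_0} R_m$ and $\Lambda_{\infty} = \varinjlim_m \Lambda_m$. For $S = \Lambda_m[1/p]$ we have $Y = \mc{M}_m$, and we write $\ol{\mc{M}}_m$ for $\ol{Y}$.

\begin{prop}\label{perfectoid}
The diamond $\ol{\mc{M}}_{\infty} = \varprojlim_m \ol{\mc{M}}_m$ is an affinoid perfectoid space $\Spa(\mc{A}, \mc{A}^+)$, and $\Lambda_{\infty}[1/p]$ has dense image in $\mc{A}$.
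\end{prop}

\begin{proof}
The $p$-th powers form a subring of $\Lambda_{\infty}/\varpi$. By Lemma \ref{frob} it contains the image of every $R_m$, and in particular the $u_i$. Every element of $\mc{O}_C/\varpi$ is a $p$-th power, so every element of $\Lambda/\varpi$ is of the form $\sum_{0 \leq \nu_i < p} u^{\nu} f_{\nu}^p$. Hence Frobenius is surjective on $\Lambda_{\infty}/\varpi$.

It follows that each element of $\Lambda_{\infty}/\varpi$ has a lift to the $p$-adic completion $\widehat{\Lambda}_{\infty}$ which admits a compatible system of $p$-power roots. We get a surjection
$$\mc{O}_C \langle Z_j^{1/p^{\infty}} : j \in J \rangle \ra \widehat{\Lambda}_{\infty}$$
for some set $J$. The points of $\ol{\mc{M}}_{\infty}$ with values in $\Spa(A,A^+)$ are the $\mc{O}_C$-algebra maps $\widehat{\Lambda}_{\infty} \ra A^+$. So $\ol{\mc{M}}_{\infty}$ is the vanishing locus of an ideal in the affinoid perfectoid space attached to $C \langle Z_j^{1/p^{\infty}} \rangle$. By Lemma II.2.2 of \cite{sc3}, such a locus is affinoid perfectoid, and the functions on the ambient space have dense image in its ring of functions.
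\end{proof}

\section{A comparison theorem}

In this section we prove our substitute for the theorem of Berkovich.

\begin{theo}\label{comparison}
Let $S$ be a finite \'etale $\Lambda[1/p]$-algebra, and let $Y \ra \ol{Y}$ be as in \ref{bounded}. For all $i \geq 0$ and $s \geq 1$ the restriction map
$$H^i(\ol{Y}, \mb{Z}/p^s) \ra H^i(Y, \mb{Z}/p^s)$$
is an isomorphism.
\end{theo}

\subsection{General facts and definitions}\label{facts}

Fix $t \in C^{\flat}$ with $|t^{\sharp}| = |p|^{1/2}$. For $\delta \in \mb{Z}[1/p]$ we also write $t^{\delta}$ for $(t^{\delta})^{\sharp} \in C$. On the v-site of a diamond over $C$ we then have $\mc{O}^+/t = \mc{O}^{\flat +}/t$. A module is almost zero if it is killed by $t^{\epsilon}$ for all $\epsilon > 0$. Almost zero modules are stable under extensions, limits and colimits.

We compute cohomology on the v-site, and we use three standard facts.

(a) For an \'etale sheaf on a locally spatial diamond, \'etale cohomology and v-cohomology agree. \'Etale cohomology turns cofiltered limits of spatial diamonds into direct limits (\cite{sc5}, Propositions 14.7--14.9).

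(b) On an affinoid perfectoid space, the higher cohomology of $\mc{O}^{\flat}$ is zero, and that of $\mc{O}^+$ and $\mc{O}^{\flat +}$ is almost zero (\cite{sc5}, Proposition 8.8).

(c) Let $\tilde{Z} \ra Z$ be a torsor under a profinite group $H$, with $\tilde{Z}$ affinoid perfectoid. Then the natural map $H^i(H, \mc{O}^+(\tilde{Z})/t) \ra H^i(Z, \mc{O}^+/t)$ is an almost isomorphism. This follows from (b), applied to the spaces $\tilde{Z} \times H^j$.

\subsection{The toric tower}

The elements $T_i = 1 + u_i$ are units of $\Lambda$. Let $\ol{B}_l \ra \ol{B}$ be the finite \'etale cover obtained by adjoining their $p^l$-th roots. We denote by $B_l$, $\mb{B}_l$, $\ol{Y}_l$, $Y_l$ its pull-backs, and we allow $l = \infty$ for the limits. These are towers with group $\Gamma = \mb{Z}_p(1)^d$. We put $\Gamma_l = p^l \Gamma$.

Let $\tilde{\Lambda}$ be the $p$-adic completion of $\Lambda[T_1^{1/p^{\infty}}, \dots, T_d^{1/p^{\infty}}]$. It has no $p$-torsion, and
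$$\tilde{\Lambda}/p = \varinjlim_l \prod_{\mb{Z}} (\mc{O}_C/p)[[u_1^{1/p^l}, \dots, u_d^{1/p^l}]], \qquad u_i^{1/p^l} = T_i^{1/p^l} - 1.$$
So Frobenius is an isomorphism $\tilde\Lambda/p^{1/p} \simeq \tilde\Lambda/p$. Therefore $\ol{B}_{\infty}$ is affinoid perfectoid, and $\tilde\Lambda \ra \mc{O}^+(\ol{B}_{\infty})$ is an almost isomorphism (\cite{sc1}, \S 5).

Let $I = (\mb{Z}[1/p] \cap [0,1))^d$. We introduce the discrete $\Gamma$-module
$$V = \bigoplus_{a \in I} (\mc{O}_C/t) \cdot T^a,$$
and its submodules $V_l \subset V^{\Gamma_l}$, spanned by the finitely many $T^a$ with $p^l a \in \mb{Z}^d$. Expanding in the monomials $u^{\nu}$, $\nu \in \mb{N}^d$, we have
\begin{equation}\label{expansion}
\tilde\Lambda/t = \varinjlim_l \prod_{\mb{Z} \times \mb{N}^d} V_l.
\end{equation}

\begin{lemm}\label{uniform}
For every $\epsilon > 0$ there is $j \geq 1$ such that, for all $l$:

(i) the image of the restriction $H^i(\Gamma_l, V) \ra H^i(\Gamma_{l+j}, V)$ is killed by $t^{\epsilon}$ for $i > 0$;

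(ii) $t^{\epsilon} V^{\Gamma_l} \subset V_{l+j}$.
\end{lemm}

\begin{proof}
Choose $j \geq 1$ such that $\zeta - 1$ divides $t^{\epsilon}$, for $\zeta$ a primitive $p^j$-th root of unity. We treat each summand $N = (\mc{O}_C/t) T^a$ separately. Let $p^r$ be the order of $a$ in $(\mb{Q}/\mb{Z})^d$.

If $r \geq l+j$, some element of $\Gamma_l$ acts on $N$ by $\zeta$. As $\Gamma_l$ is abelian, $\zeta - 1$ kills $H^i(\Gamma_l, N)$ for all $i \geq 0$.

If $r < l+j$, then $N \subset V_{l+j}$ and $\Gamma_{l+j-1}$ acts trivially on $N$. So $H^i(\Gamma_{l+j-1}, N) = \Hom(\wedge^i \Gamma_{l+j-1}, N)$. For $i>0$ this restricts to zero on $\Gamma_{l+j}$, because $pN = 0$.
\end{proof}

We now compute the cohomology of the open polydiscs.

\begin{prop}\label{disc}
There are almost isomorphisms, compatible with the change of $l$,
$$H^i(B_l, \mc{O}^+/t) \simeq \prod_{\mb{Z} \times \mb{N}^d} H^i(\Gamma_l, V).$$
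For $i = 0$ they are given by the expansion in the monomials $u^{\nu}$.
\end{prop}

\begin{proof}
It is enough to treat one copy of $\mb{B}$. For $\delta \in \{1, 1/p, 1/p^2, \dots\}$, let $\mb{B}(\delta)$ be the closed polydisc $|u_i| \leq |t^{\delta}|$, and let $\mb{B}_l(\delta)$ be its preimage in $\mb{B}_l$. As $\delta \ra 0$ these exhaust $\mb{B}_l$.

\emph{Step 1: a closed polydisc.} The space $\mb{B}_{\infty}(\delta)$ is a rational subset of the perfectoid torus with ring $C\langle T_i^{\pm 1/p^{\infty}} \rangle$. On the tilt of the torus put $x_i = T_i^{\flat} - 1$. Then $x_i^{\sharp} \equiv u_i \bmod p$, so $\mb{B}_{\infty}(\delta)$ is also defined by $|x_i^{\sharp}| \leq |t^{\delta}|$. By Theorem 6.3 of \cite{sc1}, its tilt is the perfectoid unit polydisc with coordinates $y_i = x_i/t^{\delta}$. This gives an almost isomorphism
\begin{equation}\label{tilt}
\mc{O}^+(\mb{B}_{\infty}(\delta))/t \simeq (\mc{O}_C/t)[y_1^{1/p^{\infty}}, \dots, y_d^{1/p^{\infty}}] = \bigoplus_{a \in I} (\mc{O}_C/t)[y] \cdot y^a.
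\end{equation}
It sends $T^a$ to $(1+x)^a$. It sends $u_i/t^{\delta}$ to $y_i$, because $t$ divides $p/t^{\delta}$.

Consider the $\Gamma$-equivariant map
$$E_{\delta} := \bigoplus_{\nu \in \mb{N}^d} V \cdot (u/t^{\delta})^{\nu} \ra \mc{O}^+(\mb{B}_{\infty}(\delta))/t,$$
where $\Gamma$ fixes the $u_i$. The source is free over $(\mc{O}_C/t)[y]$ on the $T^a$. By the binomial formula, the families $((1+x)^a)_{a \in I}$ and $(x^a)_{a \in I}$ are two bases of the same $\mb{F}_p$-subspace of $\mb{F}_p[x^{1/p^{\infty}}]$. Moreover $x^a = t^{\delta |a|} y^a$, where $|a| = \sum a_i < d$. So, after a change of basis in the source, our map to the right hand side of (\ref{tilt}) is diagonal with entries $t^{\delta |a|}$. Its kernel and cokernel are killed by $t^{d \delta}$. Using (c), we conclude that the kernel and the cokernel of
\begin{equation}\label{approx}
H^i(\Gamma_l, E_{\delta}) \ra H^i(\mb{B}_l(\delta), \mc{O}^+/t)
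\end{equation}
are killed by $t^{2n\delta}$. These maps are compatible with the change of $\delta$ and of $l$.

\emph{Step 2: the limit.} We use the following remark.

$(*)$ Consider a map of inverse systems indexed by $\delta$ whose kernel and cokernel at the stage $\delta$ are killed by $t^{c\delta}$, for a constant $c$. Then it induces almost isomorphisms on $\varprojlim$ and on $\varprojlim^1$.

Indeed, for each $\epsilon > 0$ the kernel and the cokernel are killed by $t^{\epsilon}$ from some stage on.

Put $H = H^i(\Gamma_l, V)$, so that $H^i(\Gamma_l, E_{\delta}) = \bigoplus_{\nu} H$. On the summand of index $\nu$, the transition map from $\delta/p$ to $\delta$ is the multiplication by $t^{(\delta - \delta/p)|\nu|}$. As $tH = 0$, it is zero for all but finitely many $\nu$. Hence we may replace $\bigoplus_{\nu}$ by $\prod_{\nu}$ without changing $\varprojlim$ or $\varprojlim^1$, and then we may treat each $\nu$ separately.

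For a fixed $\nu$, the constant system $H \cdot u^{\nu}$ maps to the system $H \cdot (u/t^{\delta})^{\nu}$ by the multiplication by $t^{\delta |\nu|}$. Applying $(*)$ to this map, we see that $\varprojlim_{\delta} H^i(\Gamma_l, E_{\delta})$ is almost $\prod_{\nu} H \cdot u^{\nu}$ and that $\varprojlim^1_{\delta}$ is almost zero. Applying $(*)$ to (\ref{approx}), we get the same conclusions for the system $H^i(\mb{B}_l(\delta), \mc{O}^+/t)$. The Milnor exact sequence for the exhaustion of $\mb{B}_l$ finishes the proof.
\end{proof}

\begin{coro}\label{base}
For every $i$, the restriction map
$$\varinjlim_l H^i(\ol{B}_l, \mc{O}^+/t) \ra \varinjlim_l H^i(B_l, \mc{O}^+/t)$$
is an almost isomorphism.
\end{coro}

\begin{proof}
By (c), the source is almost $\varinjlim_l H^i(\Gamma_l, \tilde\Lambda/t)$. This is $\tilde\Lambda/t$ for $i = 0$ and zero for $i>0$. By Proposition \ref{disc}, the target is almost $\varinjlim_l \prod H^i(\Gamma_l, V)$. The integer $j$ of Lemma \ref{uniform} works for all the factors of the product at once. So the target is almost zero for $i > 0$, and for $i = 0$ it is almost $\varinjlim_l \prod V_l$. We conclude by (\ref{expansion}).
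\end{proof}

\subsection{Finite \'etale covers}

We pass from $B$ to $Y$ by almost purity.

\begin{prop}\label{cover}
For every $i$, the map $H^i(\ol{Y}, \mc{O}^+/t) \ra H^i(Y, \mc{O}^+/t)$ is an almost isomorphism.
\end{prop}

\begin{proof}
For a sheaf $\mc{G}$ of $\mc{O}^+/t$-modules on some $\ol{B}_{l_0}$, consider the map
$$\theta_{\mc{G}} : \varinjlim_l H^i(\ol{B}_l, \mc{G}) \ra \varinjlim_l H^i(B_l, \mc{G}).$$
It is functorial in $\mc{G}$. Let $f : \ol{Y} \ra \ol{B}$ be the projection and $\mc{E} = f_*(\mc{O}^+/t)$. We first show that $\theta_{\mc{E}}$ is an almost isomorphism.

Fix $\epsilon > 0$. By Theorem 7.9 of \cite{sc1}, the space $\ol{Y}_{\infty}$ is affinoid perfectoid with ring $S \otimes_{\Lambda} \tilde\Lambda$, and $\mc{O}^+(\ol{Y}_{\infty})$ is almost finite \'etale over $\tilde\Lambda$. Let $e$ be the idempotent of the diagonal in $\ol{Y}_{\infty} \times_{\ol{B}_{\infty}} \ol{Y}_{\infty}$. We can then write $t^{\epsilon} e = \sum_{j=1}^N a_j \otimes b_j$ with $a_j, b_j \in \mc{O}^+(\ol{Y}_{\infty})$. This means that
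$$t^{\epsilon} z = \sum_{j=1}^N a_j \Tr(b_j z)$$
for every local section $z$ of $f_* \mc{O}^+$ over $\ol{B}_{\infty}$.

The subring $S[T^{1/p^{\infty}}]$ is dense in $S \otimes_{\Lambda} \tilde\Lambda$. So there are functions $a_j'$, $b_j'$ on some $\ol{Y}_{l_0}$ which are congruent to $a_j$, $b_j$ modulo $t \mc{O}^+(\ol{Y}_{\infty})$. They lie in $\mc{O}^+(\ol{Y}_{l_0})$, since $\ol{Y}_{\infty}$ covers $\ol{Y}_{l_0}$. They define maps of sheaves on $\ol{B}_{l_0}$
$$\mc{E} \ra (\mc{O}^+/t)^N \ra \mc{E}, \qquad z \mapsto (\Tr(b_j' z))_j, \qquad (c_j)_j \mapsto \sum_j a_j' c_j.$$
The composite is $t^{\epsilon}$, as we can check on the cover $\ol{B}_{\infty}$. Hence the multiplication by $t^{\epsilon}$ on the kernel of $\theta_{\mc{E}}$ factors through the kernel of $\theta_{(\mc{O}^+/t)^N}$, and likewise for the cokernels. The latter are almost zero by Corollary \ref{base}. As $\epsilon$ was arbitrary, $\theta_{\mc{E}}$ is an almost isomorphism.

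Since $f$ is finite \'etale, $\theta_{\mc{E}}$ is the map $\varinjlim_l H^i(\ol{Y}_l, \mc{O}^+/t) \ra \varinjlim_l H^i(Y_l, \mc{O}^+/t)$. The direct limit of the Hochschild-Serre spectral sequences of the covers $Y_l \ra Y$ is
$$H^a\big(\Gamma, \varinjlim_l H^b(Y_l, \mc{O}^+/t)\big) \Rightarrow H^{a+b}(Y, \mc{O}^+/t).$$
We conclude by comparing it with the same spectral sequence for $\ol{Y}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comparison}]
By d\'evissage we may take $s = 1$. For a v-sheaf $\mc{G}$ on $\ol{Y}$, let $c(\mc{G})$ be the cone of $R\Gamma(\ol{Y}, \mc{G}) \ra R\Gamma(Y, \mc{G})$. By Proposition \ref{cover} and induction on $N$, the cohomology of $c(\mc{O}^{\flat +}/t^N)$ is almost zero. We have $\mc{O}^{\flat +} = R\varprojlim_N \mc{O}^{\flat +}/t^N$ on the v-site, so the cohomology of $c(\mc{O}^{\flat +})$ is almost zero as well. In particular it is killed by $t$.

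The Artin-Schreier map $z \mapsto z^p - z$ gives exact sequences
$$0 \ra \mb{F}_p \ra t^{-N} \mc{O}^{\flat +} \ra t^{-pN} \mc{O}^{\flat +} \ra 0,$$
which form a direct system for $N \geq 0$. On the last two terms, the transition maps are isomorphic to the multiplications by $t$ and $t^p$ on $\mc{O}^{\flat +}$. So they induce zero on the cohomology of $c$. Taking the direct limit of the long exact sequences, we get $c(\mb{F}_p) = 0$.
\end{proof}

\section{The fundamental representation}

\subsection{Vanishing result}

\begin{defi}
For a finite abelian group $N$ we put $H^i_{LT}(N) = \varinjlim_K H^i(\mc{M}_K, N)$, and we write $H^i_{LT}$ for $H^i_{LT}(k)$. We put $U = \varinjlim_K \mc{O}(\mc{M}_K)^{\times}$.
\end{defi}

These groups carry an action of $G \times D^{\times} \times W_F$, and the action of $G$ is smooth.

\begin{theo}\label{vanishing}
For every $s \geq 1$ we have $H^i_{LT}(\mb{Z}/p^s) = 0$ for all $i \geq 2$, and the Kummer map is a $G \times D^{\times} \times W_F$-equivariant isomorphism
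$$U/U^{p^s} \simeq H^1_{LT}(\mu_{p^s}).$$
\end{theo}

\begin{proof}
By Theorem \ref{comparison}, fact (a) of \ref{facts} and Proposition \ref{perfectoid}, we have
$$H^i_{LT}(\mb{Z}/p^s) \simeq \varinjlim_m H^i(\ol{\mc{M}}_m, \mb{Z}/p^s) \simeq H^i(\Spa(\mc{A}, \mc{A}^+), \mb{Z}/p^s).$$
For $i \geq 2$ and $s=1$ the last group vanishes, by fact (b) and the sequence $0 \ra \mb{F}_p \ra \mc{O}^{\flat} \ra \mc{O}^{\flat} \ra 0$. The vanishing for all $s$ follows by d\'evissage.

The Kummer map is injective at each finite level, so it remains to prove surjectivity. We have $H^1_{\textrm{\'et}}(\Spa(\mc{A}, \mc{A}^+), \mb{G}_m) = \Pic(\mc{A})$ by Theorem 8.2.22 of \cite{kl}. The Picard group of a perfectoid algebra is uniquely $p$-divisible (\cite{bs}, Corollary 9.7). Hence every class in $H^1(\Spa(\mc{A},\mc{A}^+), \mu_{p^s})$ is the Kummer class of some $h \in \mc{A}^{\times}$.

By density, there are $m$ and $g \in \Lambda_m[1/p]$ with $g/h \in 1 + p^{s+2} \mc{A}^+$. Then $g/h$ is a $p^s$-th power in $\mc{A}^{\times}$. The function $g$ vanishes nowhere on $\ol{\mc{M}}_{\infty}$, hence nowhere on $\ol{\mc{M}}_m$. So it restricts to a unit on $\mc{M}_m$, and our class is the Kummer class of this unit.
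\end{proof}

In particular, the completed cohomology $\varprojlim_s H^i_{LT}(\mu_{p^s})$ is zero for $i \geq 2$, and for $i = 1$ it is the $p$-adic completion of $U$.

\subsection{Two consequences}

The vanishing is in fact uniform in the class.

\begin{coro}\label{level}
For all $m \geq 0$, $s \geq 1$ and $i \geq 2$ there is $m' \geq m$ such that the map
$$H^i(\mc{M}_m^{(0)}, \mb{Z}/p^s) \ra H^i(\mc{M}_{m'}^{(0)}, \mb{Z}/p^s)$$
is zero.
\end{coro}

\begin{proof}
Otherwise, for each $h \geq m$ there is a class $c_h$ on $\mc{M}_m^{(0)}$ which is non-zero at the level $h$. Put $c_h = 0$ for $h < m$. The family $(c_h)_{h \in \mb{Z}}$ is a class on $\mc{M}_m = \mb{Z} \times \mc{M}_m^{(0)}$ which is non-zero at every level. This contradicts Theorem \ref{vanishing}.
\end{proof}

\begin{coro}\label{divisible}
For every $i \geq 1$, the group $P^i = \varinjlim_K H^i_{\textrm{\'et}}(\mc{M}_K, \mb{G}_m)$ is uniquely $p$-divisible.
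\end{coro}

\begin{proof}
The Kummer sequence gives exact sequences $0 \ra P^{i-1}/p \ra H^i_{LT}(\mu_p) \ra P^i[p] \ra 0$, with $P^0 = U$. Apply Theorem \ref{vanishing}.
\end{proof}

\section{Admissible representations}

In this section we relate $U$ and $H^1_{LT}$ to Scholze's functor. We write $\Ext_{\mb{Z}[G]}$ for extensions of smooth $\mb{Z}[G]$-modules and $\Ext_G$ for extensions of smooth $k$-representations. For a $k$-vector space $N$ we write $N^{\vee}$ for the full linear dual. By the trace, this is also the $\mb{F}_p$-linear dual, and $- \otimes_{\mb{F}_p} k$ is right adjoint to the restriction of scalars. So in the proofs of this section we may and do assume that $k = \mb{F}_p$.

\subsection{Scholze's functor}

Put $\mb{P} = \mb{P}^d_C$. The period maps $\mc{M}_K \ra \mb{P}$ of Gross and Hopkins (\cite{gh}) are \'etale, with geometric fibres $G/K$. In the limit they make $\mc{M}_{\infty} = \varprojlim_K \mc{M}_K$ a $G$-torsor over $\mb{P}$, equivariantly for $D^{\times} \times W_F$.

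A smooth $G$-set $\Sigma = \coprod_j G/K_j$ defines an \'etale sheaf $\mc{F}_{\Sigma}$ on $\mb{P}$, represented by $\mc{M}_{\infty} \times^G \Sigma = \coprod_j \mc{M}_{K_j}$. Its stalks are isomorphic to $\Sigma$, and its specialisation maps are bijective, so it is overconvergent. The functor $\Sigma \mapsto \mc{F}_{\Sigma}$ commutes with colimits and finite limits, as one sees on stalks. Hence it is the pull-back along a morphism $\alpha$ from the \'etale topos of $\mb{P}$ to the topos of smooth $G$-sets. By adjunction $(\alpha_* \mc{G})^K = \mc{G}(\mc{M}_K)$. So, for an abelian sheaf $\mc{G}$ and a smooth $G$-module $\pi$, we have
\begin{equation}\label{adjunction}
R^i \alpha_* \mc{G} = \varinjlim_K H^i_{\textrm{\'et}}(\mc{M}_K, \mc{G}), \qquad \RHom(\pi, R\alpha_* \mc{G}) = \RHom(\mc{F}_{\pi}, \mc{G}).
\end{equation}
The second formula holds over $\mb{Z}$, and also over $\mb{F}_p$ when $\pi$ and $\mc{G}$ are killed by $p$.

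For a smooth representation $\pi$, the sheaf $\mc{F}_{\pi}$ is the one of \cite{sc4}, and $\mc{S}^i(\pi) = H^i(\mb{P}, \mc{F}_{\pi})$. We recall Theorem 3.2 of \cite{sc4}.

\begin{theo}[Scholze]\label{scholze}
Let $\pi$ be an admissible $\mb{F}_p$-representation of $G$.

(i) The representation $\mc{S}^i(\pi)$ of $D^{\times}$ is admissible, and it is zero for $i > 2d$.

(ii) The map $\mc{S}^i(\pi) \otimes \mc{O}_C/p \ra H^i(\mb{P}, \mc{F}_{\pi} \otimes \mc{O}^+/p)$ is an almost isomorphism.

(iii) If $\pi$ is injective as a smooth representation of $\GL_n(\mc{O}_F)$, then $\mc{S}^i(\pi) = 0$ for $i > d$.
\end{theo}

\subsection{Duality}

To a rigid space $Z$ over $C$, Mann attaches a category $\mc{D}(Z)$ of solid almost $\mc{O}^+/p$-modules with a Frobenius structure. We need the following results (\cite{ma}, Theorems 1.2.4, 1.2.7 and 1.2.8; see also \S 1.2 of \cite{hm}).

(M1) The functor $\mc{R} = - \otimes \mc{O}^{+}/p$, from overconvergent complexes of \'etale $\mb{F}_p$-sheaves on $Z$ to $\mc{D}(Z)$, is fully faithful.

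(M2) If $f : Z \ra \Spa(C,\mc{O}_C)$ is proper and smooth of pure dimension $d$, then $f_*$ has a right adjoint $f^!$, and $f^! \mc{R}(\mb{F}_p) \simeq \mc{R}(\mb{F}_p(d))[2d]$.

Mann deduces Poincar\'e duality for local systems from these. His argument applies to any overconvergent sheaf which satisfies the primitive comparison theorem; compare \cite{hm} and \cite{py}. We write it out in our case. Below, $\Ext_{\mb{P}}$ and $\RHom_{\mb{P}}$ refer to \'etale $\mb{F}_p$-sheaves.

\begin{prop}\label{duality}
For admissible $\pi$, the Yoneda pairing with values in $H^{2d}(\mb{P}, \mb{F}_p(d)) = \mb{F}_p$ induces a $D^{\times} \times W_F$-equivariant isomorphism
$$\Ext^i_{\mb{P}}(\mc{F}_{\pi}, \mb{F}_p(d)) \simeq \mc{S}^{2d-i}(\pi)^{\vee}.$$
\end{prop}

\begin{proof}
Let $f$ be the structure map of $\mb{P}$. Theorem \ref{scholze}.(ii) says that the natural map $\mc{R}(R\Gamma(\mb{P}, \mc{F}_{\pi})) \ra f_* \mc{R}(\mc{F}_{\pi})$ is an isomorphism (it is reproved in this language in \cite{hm}). Together with (M1) and (M2), this gives
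\begin{align*}
\RHom_{\mb{P}}(\mc{F}_{\pi}, \mb{F}_p(d)[2d]) &\simeq \RHom(\mc{R}(\mc{F}_{\pi}), f^! \mc{R}(\mb{F}_p)) \\
&\simeq \RHom(f_* \mc{R}(\mc{F}_{\pi}), \mc{R}(\mb{F}_p)) \\
&\simeq \RHom_{\mb{F}_p}(R\Gamma(\mb{P}, \mc{F}_{\pi}), \mb{F}_p).
\end{align*}
The same chain of isomorphisms holds with $\mb{F}_p(d)$ in place of $\mc{F}_{\pi}$. There it sends the identity to a non-zero linear form $\tau$ on the line $H^{2d}(\mb{P}, \mb{F}_p(d))$. By naturality, the chain sends any $\beta \in \Ext^i_{\mb{P}}(\mc{F}_{\pi}, \mb{F}_p(d))$ to $\tau \circ H^{2d-i}(\beta)$. So it is the Yoneda pairing, up to a non-zero scalar. This pairing is equivariant, and $D^{\times} \times W_F$ acts trivially on $H^{2d}(\mb{P}, \mb{F}_p(d))$.
\end{proof}

\subsection{Comparison}

We can now prove our second main result.

\begin{theo}\label{main}
Let $\pi$ be an admissible $k$-representation of $G$.

(i) For every $i$ there is a $D^{\times} \times W_F$-equivariant isomorphism, functorial in $\pi$,
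$$\Ext^i_{\mb{Z}[G]}(\pi, U) \simeq \mc{S}^{2n-2-i}(\pi)^{\vee}(2-n).$$

(ii) There is a $D^{\times} \times W_F$-equivariant long exact sequence, functorial in $\pi$,
$$\cdots \ra \Ext^i_G(\pi, H^0_{LT}) \ra \mc{S}^{2d-i}(\pi)^{\vee}(-d) \ra \Ext^{i-1}_G(\pi, H^1_{LT}) \ra \Ext^{i+1}_G(\pi, H^0_{LT}) \ra \cdots$$
The group $W_F$ acts on the terms $\Ext^i_G(\pi, H^0_{LT})$ through an abelian quotient.
\end{theo}

\begin{proof}
(i) We have $U = \alpha_* \mb{G}_m$. By Corollary \ref{divisible}, $p$ acts invertibly on the cone of $U \ra R\alpha_* \mb{G}_m$. As $p$ kills $\pi$, the $\RHom$ from $\pi$ to this cone is zero. By (\ref{adjunction}) we get
$$\RHom_{\mb{Z}[G]}(\pi, U) \simeq \RHom_{\mb{Z}[G]}(\pi, R\alpha_* \mb{G}_m) \simeq \RHom_{\mb{Z}}(\mc{F}_{\pi}, \mb{G}_m),$$
the last term being computed in abelian \'etale sheaves on $\mb{P}$. The Kummer sequence says that $R\mc{H}om_{\mb{Z}}(\mb{F}_p, \mb{G}_m) = \mu_p$. So the last term is $\RHom_{\mb{P}}(\mc{F}_{\pi}, \mu_p)$. We conclude by Proposition \ref{duality}, twisted by $1-d = 2-n$.

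(ii) By Theorem \ref{vanishing} we have a distinguished triangle
$$H^0_{LT} \ra R\alpha_* \mb{F}_p \ra H^1_{LT}[-1].$$
Apply $\RHom_G(\pi, -)$ to it, and use (\ref{adjunction}) and Proposition \ref{duality}. The last assertion holds because $W_F$ acts on the connected components of the tower through an abelian quotient.
\end{proof}

\section{The mod $p$ Langlands correspondence}

\subsection{Multiplicity spaces}

The Galois action lets us discard the contribution of $H^0_{LT}$.

\begin{theo}\label{mult}
Let $\pi$ be an admissible $k$-representation of $G$. Let $\bar\rho$ be an absolutely irreducible $k$-representation of $W_F$ of finite dimension at least two.

(i) Suppose that $\mc{S}^{n-1}(\pi) \simeq \bar\rho \otimes \sigma$ for a representation $\sigma$ of $D^{\times}$. Then there is a $D^{\times}$-equivariant isomorphism
$$\Hom_{W_F}\big(\bar\rho^{\vee}(1-n), \Ext^{n-2}_G(\pi, H^1_{LT})\big) \simeq \sigma^{\vee}.$$

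(ii) Suppose that $n \geq 3$ and that $\mc{S}^j(\pi) = 0$ for $j > n-1$. Then for all $i$ we have
$$\Hom_{G \times W_F}(\pi \otimes \bar\rho, H^i_{LT}) = 0.$$
\end{theo}

\begin{proof}
The commutator subgroup of $W_F$ acts non-trivially on every twist of $\bar\rho$ and of $\bar\rho^{\vee}$. So these representations have no non-zero map to a module on which $W_F$ acts through an abelian quotient.

(i) Take $i = d$ in Theorem \ref{main}.(ii). As a $W_F$-module, $\mc{S}^d(\pi)^{\vee}(-d) = \bar\rho^{\vee}(-d) \otimes \sigma^{\vee}$ is a direct sum of copies of $\bar\rho^{\vee}(-d)$. So is the image of $\Ext^d_G(\pi, H^0_{LT})$ in it, and hence this image is zero. We get an exact sequence
$$0 \ra \bar\rho^{\vee}(-d) \otimes \sigma^{\vee} \ra \Ext^{d-1}_G(\pi, H^1_{LT}) \ra \Ext^{d+1}_G(\pi, H^0_{LT}).$$
It remains to apply $\Hom_{W_F}(\bar\rho^{\vee}(-d), -)$, which kills the last term.

(ii) The case $i = 0$ is clear, and the case $i \geq 2$ follows from Theorem \ref{vanishing}. Since $2d - 1 > d$, Theorem \ref{main}.(ii) embeds $\Hom_G(\pi, H^1_{LT})$ in $\Ext^2_G(\pi, H^0_{LT})$. This gives the case $i=1$.
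\end{proof}

\subsection{Hecke eigenspaces}

We first take $n = 2$, in the global setting of \cite{sc4}. Let $E$ be a totally real field with a place $\mf{p}$ such that $E_{\mf{p}} = F$. Fix a totally definite quaternion algebra over $E$ which is split at $\mf{p}$, and a level away from $\mf{p}$. Let $\bar{r} : \Gal(\bar{E}/E) \ra \GL_2(k)$ be absolutely irreducible and modular for these data. Let $\pi(\bar{r})$ be the corresponding Hecke eigenspace in the mod $p$ automorphic forms. It is an admissible representation of $\GL_2(F)$, and it is the usual global candidate for the mod $p$ Langlands correspondence. Let $\bar\rho$ be the restriction of $\bar{r}$ to $W_F$.

\begin{coro}\label{gltwo}
Suppose that $\bar\rho$ is absolutely irreducible. Then $\mc{S}^1(\pi(\bar r)) \simeq \bar\rho \otimes \sigma$ for an infinite-dimensional admissible representation $\sigma$ of $D^{\times}$, and
$$\Hom_{\GL_2(F) \times W_F}\big(\pi(\bar{r}) \otimes \bar\rho^{\vee}(-1), H^1_{LT}\big) \simeq \sigma^{\vee}.$$
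In particular, if $\pi(\bar{r})$ is irreducible, then $\pi(\bar{r}) \otimes \bar\rho^{\vee}$ embeds in $U \otimes_{\mb{Z}} k$.
\end{coro}

\begin{proof}
The first assertion is due to Scholze. By Proposition 7.7 and Theorem 1.4 of \cite{sc4}, the representation $\mc{S}^1(\pi(\bar r))$ embeds in a direct sum of copies of $\bar\rho$. By Theorem 1.5 of \cite{sc4} it is infinite-dimensional. The second assertion is Theorem \ref{mult}.(i). For the third, we use $H^1_{LT}(1) \simeq U \otimes k$ and the irreducibility of $\pi(\bar r) \otimes \bar\rho^{\vee}$.
\end{proof}

Note that $\bar\rho^{\vee}(-1)$ is a twist of $\bar\rho$. For $F = \mb{Q}_p$, Chojecki proposed such a multiplicity space, which he called $\sigma_{LT}$, as the mod $p$ Jacquet-Langlands correspondence (\cite{ch1}, \S 7.4). Up to normalisation, the corollary says that his candidate is the dual of Scholze's.

For $n \geq 3$, Liu has verified the hypothesis of Theorem \ref{mult}.(i), with $\sigma \neq 0$, for Hecke eigenspaces on certain definite unitary groups whose local Galois representation is irreducible (\cite{li}, Theorem 1.5). His result is conditional: among other things, it assumes flatness over the Hecke algebra. Under his assumptions, the local Galois representation therefore occurs, up to a dual and a twist, in $\Ext^{n-2}_G(\pi(\bar{r}), H^1_{LT})$.

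\subsection{Completed homology}

For full spaces of automorphic forms we have an unconditional statement for every $n$. Let $\Delta \subset G$ be a discrete, cocompact, torsion-free subgroup, and let $\pi_{\Delta}$ be the space of locally constant functions $\Delta \backslash G \ra k$.

For a compact open subgroup $J \subset D^{\times}$, the quotient $\mc{M}_{\infty}/J$ is the Drinfeld space of level $J$, by the isomorphism of Faltings (\cite{sw}, Theorem 7.2.3). So $X_J = \Delta \backslash \mc{M}_{\infty}/J$ is a proper smooth rigid space of dimension $d$. The Shimura varieties with Drinfeld uniformisation are built from such spaces. We put
$$\tilde{H}_i = \big(\varinjlim_J H^i(X_J, k)\big)^{\vee}.$$

\begin{coro}
We have $\Ext^i_{\mb{Z}[G]}(\pi_{\Delta}, U) \simeq \tilde{H}_{2n-2-i}(2-n)$ for all $i$, and this group is zero for $i < n-1$. There is a $D^{\times} \times W_F$-equivariant map
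$$\tilde{H}_{n-1}(1-n) \ra \Ext^{n-2}_G(\pi_{\Delta}, H^1_{LT})$$
on whose kernel and cokernel $W_F$ acts through an abelian quotient. If $n \geq 3$, then $\pi_{\Delta}$ satisfies the conclusion of Theorem \ref{mult}.(ii).
\end{coro}

\begin{proof}
We argue as in \S 6 of \cite{sc4}. After pull-back to $\mc{M}_{\infty}$, the map $\Delta \backslash \mc{M}_{\infty} \ra \mb{P}$ becomes a projection whose fibre is the profinite set $\Delta \backslash G$. So the derived direct image of $k$ is $\mc{F}_{\pi_{\Delta}}$. As $\Delta \backslash \mc{M}_{\infty} = \varprojlim_J X_J$, fact (a) of \ref{facts} gives $\mc{S}^i(\pi_{\Delta})^{\vee} = \tilde{H}_i$.

The group $\GL_n(\mc{O}_F)$ acts freely on $\Delta \backslash G$ with finitely many orbits. Hence $\pi_{\Delta}$ is admissible and Theorem \ref{scholze}.(iii) applies to it. Everything now follows from Theorems \ref{main} and \ref{mult}.
\end{proof}

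\section{Concluding remarks}

\subsection{The global method}

In \cite{ch1}, as in the $l$-adic theory, classes on the Lubin-Tate tower come from restricting global classes to the supersingular locus. On a Shimura variety of Harris-Taylor type with Drinfeld level $\varpi^m$, the tube of each supersingular point is $\mc{M}_m^{(0)}$. By Corollary \ref{level}, all mod $p$ classes of a given degree $i \geq 2$ vanish on these tubes at some level $m'$, which does not depend on the level away from $p$. So for $n \geq 3$ this method gives nothing in the middle degree.

\subsection{Class field theory}

One form of Tate's local duality reads $\Ext^i_{\Gal(\bar F/F)}(N, \bar{F}^{\times}) \simeq H^{2-i}(F, N)^{\vee}$, for a finite Galois module $N$. Theorem \ref{main}.(i) has the same shape. The group $\GL_n(F)$ plays the role of the Galois group, the units of the Lubin-Tate tower that of $\bar{F}^{\times}$, and admissibility that of finiteness.

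\subsection{Open questions}

For $n \geq 3$ we do not know which irreducible admissible representations embed in $H^1_{LT}$. By Theorem \ref{main}.(ii), this is a question about $\mc{S}^{2n-3}$ and about extensions by $H^0_{LT}$. It is also natural to ask whether Theorem \ref{vanishing} holds for the deformation space of an arbitrary $p$-divisible group. Theorem \ref{comparison} applies in that generality, but our proof of Lemma \ref{frob} needs the formal group to have dimension one.

\end{document}
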